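\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newcommand\Def{\operatorname{Def}}
\newcommand\sign{\operatorname{sig}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Int{\operatorname{int}}
\newcommand\codim{\operatorname{codim}}
\newcommand\gr{\operatorname{gr}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\Rind}{R-Ind}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\fm{\mathfrak m}
\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\CI{{\mathcal C}^{\infty}}
\newcommand\dbarb{\bar\partial_b}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
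\newtheorem{lemma}{Lemma}

\begin{document}

\title{The Sharp Bound for the Relative Index\\
and a Proof of Lempert's Stability Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the best upper bound for the relative index of a uniformly small,
embeddable deformation of a compact strictly pseudoconvex CR 3-manifold is the
geometric genus of its Stein filling. We also prove Lempert's stability
conjecture, the existence of a stable embedding for every embeddable structure,
and the closedness of the set of embeddable structures in the $\cC^0$-topology.
\end{abstract}

\section{The Relative Index and Stability of Embeddings}

Epstein proved in~\cite{Ep4} that the relative index of an embeddable
deformation of a 3-dimensional CR-structure is bounded above, by a constant
involving both the singularities and the topology of a filling. In this paper we
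find the optimal constant for small deformations, which are the subject of the
original relative index conjecture. It depends on the singularities alone:

\begin{theorem}\label{thm1}
Let $\cS_0$ be the Szeg\H o projector of an embeddable, strictly pseudoconvex
CR-structure on a compact, connected, contact 3-manifold $(Y,H),$ and let $V_0$
be its normal Stein filling. There is an $\epsilon>0$ such that every embeddable
deformation $\Phi$ with $\|\Phi\|_{L^\infty}<\epsilon$ satisfies
\begin{equation}\label{main}
0\leq\Rind(\cS_0,\cS_1)\leq p_g(V_0)-p_g(V_1),
\end{equation}
where $\cS_1$ is its Szeg\H o projector and $V_1$ its filling. For every
reference structure the value $p_g(V_0)$ is attained by embeddable deformations
arbitrarily close to $0$ in the $\CI$-topology.
\end{theorem}

We recall the notation. The set $\Def(Y,H,\cS_0)$ of deformations consists of
the smooth bundle maps $\Phi:T^{0,1}_bY\to T^{1,0}_bY$ with
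$\|\Phi\|_{L^\infty}<1.$ The $(0,1)$-bundle of the deformed structure is the
graph of $\Phi,$ and $\cE$ denotes the set of embeddable deformations. The
relative index $\Rind(\cS_0,\cS_1)$ is the index of the Fredholm operator
$\cS_1:\Im\cS_0\to\Im\cS_1,$ see~\cite{Ep1}.

An embeddable structure $\cS_j$ bounds a normal Stein surface $V_j,$ which we
take to be compact, with boundary $Y.$ We write $X_j$ for its minimal resolution
and $\cK_j$ for the algebra of smooth CR-functions, which we identify with their
holomorphic extensions to $V_j.$ The geometric genus is
\begin{equation}
p_g(V_j)=\dim H^{0,1}(X_j)=\sum_{x\in V_j}p_g(V_j,x).
\end{equation}
The local term $p_g(V_j,x)$ vanishes precisely at smooth points and at rational
singularities. With this notation the upper bound in~\cite{Ep4} equals
\[
p_g(V_0)+\tfrac12\bigl(b_2^+(X_0)+b_2^0(X_0)\bigr).
\]
If $V_0$ is a Stein manifold this can be arbitrarily large, whereas
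\eqref{main} says that the index is zero. The non-negativity of the index for
small deformations goes back to~\cite{Ep1}. For deformations that extend to
complex structures on the \emph{same} manifold $X_0,$ the bound $p_g(V_0)$ and
the case of equality are noted in~\cite{Ep3}. What is new in Theorem~\ref{thm1}
is that nothing is assumed about the filling of the deformed structure.

A CR-embedding $f:Y\to\bbC^k$ is \emph{stable} if, whenever $\Phi_n\in\cE$ tend
to $0$ in $\CI,$ there are CR-embeddings of the deformed structures that tend to
$f$ in $\CI.$ Catlin and Lempert found unstable embeddings in~\cite{CL}.
In~\cite{Le1} Lempert proved that embeddings into $\bbC^2$ are stable, and
conjectured that all embeddings of the boundary of a Stein manifold are stable;
see also~\cite[Conjecture 1.2]{LS}. Stability has since been obtained under
cohomological hypotheses on a pseudoconcave cap~\cite{EH}, along certain
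holomorphic families~\cite{LS}, and, by combining~\cite{CCY} with~\cite{Ta}, for
positive Webster curvature. Our second theorem needs no such hypothesis. In it
$\fm_x$ is the maximal ideal of $\cO_{V_0,x},$ and $\fm_x^0=\cO_{V_0,x}.$

\begin{theorem}\label{thm2}
With $\cS_0$ as in Theorem~\ref{thm1}, let $\Phi_n\in\cE$ tend uniformly to $0.$
Suppose that $u\in\cK_0$ satisfies
\begin{equation}\label{jet}
u-u(x)\in\fm_x^{2p_g(V_0,x)}\quad\text{at each singular point }x\in V_0.
\end{equation}
Then there are $u_n\in\cK_n$ converging uniformly to $u.$ If $\Phi_n\to0$ in
$\CI,$ then they can be chosen to converge in $\CI.$ On the other hand, if
$\Rind(\cS_0,\cS_n)>0$ for infinitely many $n,$ then some element of $\cK_0$ is
not a uniform limit of functions $u_n\in\cK_n.$
\end{theorem}

Together, the two theorems give:

\begin{corollary}
Every embeddable, strictly pseudoconvex CR-structure on $Y$ has a stable
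embedding. All of its embeddings are stable if and only if its normal Stein
filling has at worst rational singularities. In particular, Lempert's conjecture
is true.
\end{corollary}

\begin{proof}[Proof of the Corollary]
Embed $V_0$ in $\bbC^N,$ with coordinates $z_k.$ Let $h_1,\dots,h_r$ generate
the ideal of polynomials that vanish to order $2p_g(V_0,x)$ at each singular
point $x.$ They have no common zero on $Y,$ so the functions $h_j$ and $h_jz_k$
embed $Y.$ These functions satisfy~\eqref{jet}. As embeddings form a
$\cC^1$-open set, this embedding is stable.

If $p_g(V_0)=0,$ then~\eqref{jet} is vacuous and every embedding is stable. If
$p_g(V_0)>0,$ then Theorem~\ref{thm1} supplies deformations of positive index
that tend to $0$ in $\CI.$ By Theorem~\ref{thm2} some $u\in\cK_0$ is not a limit
of their CR-functions, and an embedding having $u$ as a component is unstable.
\end{proof}

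The $\CI$-closedness of $\cE,$ which is the corollary in~\cite{Ep4}, also holds
with no control on derivatives:

\begin{theorem}\label{thm3}
The set $\cE$ is closed in $\Def(Y,H,\cS_0)$ in the $\cC^0$-topology.
\end{theorem}

To prove Theorem~\ref{thm1} we show that the limits of CR-functions along a
sequence $\Phi_n\to0$ form a subalgebra of finite codimension in $\cK_0.$ This
is enough to transplant $V_0,$ with a collar and neighborhoods of finitely many
points removed, into $V_n.$ The index formula then bounds the relative index by
a sum of local indices at these points. The result is a CR-analogue of Elkik's
theorems~\cite{El} on rational singularities and the geometric genus in flat
families, though no flat family is available here.

\section{Proof of the Sharp Bound}\label{sec2}

We first state the results on which the proof rests. The main one is Epstein's
formula; see~\cite{Ep3} and~\cite[Theorem 2]{Ep4}.

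\begin{theorem}[Epstein]
For any two embeddable CR-structures on $(Y,H),$
\begin{equation}
\Rind(\cS_0,\cS_1)=p_g(V_0)-p_g(V_1)
+\frac{\sign[X_0]+\chi[X_0]-\sign[X_1]-\chi[X_1]}{4}.
\end{equation}
\end{theorem}

We also use the following four facts. Here $\Psi^j_H$ denotes the Heisenberg
operators of order $j,$ and $W^{k,p}$ is the Folland--Stein space of functions
with $k$ derivatives along $H$ in $L^p.$ Recall that $W^{1,5}\subset\cC^0(Y),$
and that the $W^{k,2}$-norms define the $\CI$-topology.

\begin{itemize}
\item[(F1)] For an embeddable structure, $\cS_0\in\Psi_H^0$ and there is a
$\cP\in\Psi_H^{-1}$ with $\cP\dbarb=I-\cS_0.$ It is bounded from $L^p$ to
$W^{1,p}$ for $1<p<\infty,$ and from $W^{k,2}$ to $W^{k+1,2}.$
See~\cite[Theorem 25.20]{BG} and~\cite{FS,HY,Ko}.

\item[(F2)] If $\cS,\cS'$ are generalized Szeg\H o projectors on $(Y,H),$ then
$\cS:\Im\cS'\to\Im\cS$ has a parametrix in $\Psi^0_H.$ It is therefore Fredholm,
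of index $-\Rind(\cS,\cS'),$ whether the images are taken in $L^2,$ $W^{1,2}$ or
$\CI,$ with the same kernel and cokernel in each case. The relative index
satisfies the cocycle identity. See~\cite{EM,Ep3}.

\item[(F3)] If $O$ is a Stein open subset, possibly empty, that is Runge in a
normal Stein surface $V,$ then $H_3(V,O;\bbR)=0,$ see~\cite{AN}.

\item[(F4)] Let $D$ be a compact, polynomially convex domain in a closed normal
surface in $\bbC^N,$ with smooth strictly pseudoconvex boundary in the regular
part. A function continuous on $D$ and holomorphic in its interior is a uniform
limit of polynomials. This follows from~\cite[\S12]{HL}, applied on a
resolution, and the Oka--Weil theorem.
\end{itemize}

For a filling $V,$ with minimal resolution $X,$ set
$\beta(V)=b_2^+(X)+b_2^0(X).$ This is the largest dimension of a subspace of
$H_2(X;\bbR)$ on which the intersection form is positive semi-definite. Since
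$X\to V$ collapses only curves, (F3) gives $b_3(X)=0.$ Lefschetz duality and the
homology sequence of $(X,Y)$ then give $b_2^0(X)=b_1(Y)-b_1(X).$ Hence
\begin{equation}\label{beta}
2\beta(V)=\sign[X]+\chi[X]-1+b_1(Y),
\end{equation}
and Epstein's formula becomes
\begin{equation}\label{nu}
\Rind(\cS_0,\cS_1)=\nu(V_0)-\nu(V_1),\qquad
\nu(V)=p_g(V)+\tfrac12\beta(V)\geq0.
\end{equation}

\begin{lemma}\label{lem1}
Let $L_n$ be closed subspaces of codimension at most $m$ in a separable normed
space. Along a subsequence, the space $\{v:\dist(v,L_n)\to0\}$ has codimension
at most $m.$
\end{lemma}

\begin{proof}
An Auerbach basis of the quotient by $L_n$ gives functionals
$\ell_n^1,\dots,\ell_n^m,$ of norm at most $1,$ with
$\dist(v,L_n)\leq\sum_j|\ell^j_n(v)|.$ Along a subsequence they converge
pointwise. The space in question contains the common kernel of the limits.
\end{proof}

Let $\tau$ be either the $\cC^0$- or the $\CI$-topology, and let $\Phi_n\in\cE$
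tend to $0$ in $\tau.$ Define
\begin{equation}
A=\{u\in\cK_0:\ u_n\to u\text{ in }\tau\text{ for some sequence }u_n\in\cK_n\}.
\end{equation}
This is a subalgebra containing the constants. It can only grow when we pass to
a subsequence.

\begin{lemma}\label{lem2}
After passing to a subsequence, $m=\Rind(\cS_0,\cS_n)$ is non-negative and
independent of $n,$ and $\codim A\leq m.$
\end{lemma}

\begin{proof}
Let $\cB_nu=\cP(du\circ\Phi_n).$ A function $u\in\cK_n$ satisfies
$\dbarb u=-du\circ\Phi_n,$ and therefore
\begin{equation}\label{graph}
\cS_0u=u+\cB_nu.
\end{equation}
If $\tau=\cC^0$ we use the $W^{1,5}$-norm; if $\tau=\CI$ we use the increasing
sequence of $W^{k,2}$-norms, $k\geq1.$ By (F1) the operator norm of $\cB_n$
tends to zero for each of these. Thus $\cS_0$ is injective on $\cK_n$ for large
$n.$ By (F2), $L_n=\cS_0\cK_n$ is then a subspace of $\cK_0,$ closed in each
norm, of codimension $\Rind(\cS_0,\cS_n).$ This integer lies between $0$ and
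$\nu(V_0),$ so we may take it to be constant.

Apply Lemma~\ref{lem1} for each norm, and take a diagonal subsequence. The
resulting spaces decrease with $k$ and have codimension at most $m,$ so their
intersection also has codimension at most $m.$ For $v$ in the intersection there
are $u_n\in\cK_n$ such that $\cS_0u_n\to v$ in every norm under consideration.
By~\eqref{graph} we have $u_n\to v$ as well.
\end{proof}

We now use $A$ to compare the fillings. By~\cite{Le2}, $Y$ is a separating
hypersurface in a complex surface. Enlarging the pseudoconvex side slightly, and
embedding its Remmert reduction, we may assume that
\[
V_0=\{\rho\leq0\}\subset V'\subset\bbC^N.
\]
Here $V'$ is a closed normal surface, and $\rho$ is a plurisubharmonic
exhaustion of $V',$ which near $Y$ is smooth, strictly plurisubharmonic and free
of critical points. The sets $V^t=\{\rho\leq-t\}$ are polynomially convex.

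The kernel of the action of $A$ on $\cK_0/A$ is
$\{u\in A:u\cK_0\subset A\}.$ It is an ideal of $\cK_0$ of finite codimension;
this is a classical device, compare~\cite{Ga}. For each $j$ the ideal therefore
contains a polynomial $q_j=q_j(z_j),$ of some degree $d_j\geq1.$ Multiplying by
linear factors, we arrange that each $q_j$ vanishes at all singular points of
$V_0.$ Let $F:\bbC^N\to\bbC^{N'}$ be the map with components
\[
q_j(z_j)z^\alpha,\qquad 1\leq j\leq N,\quad 0\leq\alpha_k\leq d_k.
\]
This map is proper, the set $F^{-1}(0)$ is finite, and $F$ embeds the complement
of this set. Repeated division by the $q_k$ shows that, for any polynomial $P,$
the product $q_jP$ is a polynomial in the components of $F.$

If $C\subset\bbC^N$ is compact and polynomially convex, then so is
$F(C)\cup\{0\}.$ Indeed, its hull lies in the variety $F(\bbC^N).$ Given
$z\notin C$ with $F(z)\neq0,$ choose $j$ with $q_j(z_j)\neq0,$ and $P$ with
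$P(z)=1>\sup_C|P|.$ For large $k$ the function $q_jP^k$ excludes $F(z)$ from the
hull.

The components of $f=F|_{V_0}$ belong to $A,$ so there are holomorphic maps
$f_n:V_n\to\bbC^{N'}$ converging to $f$ uniformly on $Y.$ The set
$E=f(V_0)\cup\{0\}$ has a basis of neighborhoods that are polynomial polyhedra.
By the maximum principle,
\begin{equation}\label{hull}
\text{each neighborhood of $E$ contains $f_n(V_n)$ for all large $n.$}
\end{equation}
Let $Z$ be the finite set of zeros of $f$ in $\Int V_0.$ Then
$\Omega=\Int V_0\setminus Z$ is a connected complex manifold. The map $f$ embeds
it as an open subset of $E,$ disjoint from $f(Y)\cup\{0\}.$ Note that $f$ is
allowed to vanish at points of $Y.$

\begin{lemma}\label{lem3}
Let $U$ be open and relatively compact in $\Omega.$ For large $n$ there are
smooth open embeddings $\iota_n$ of $U$ into the regular part of $\Int V_n$ such
that, on compact subsets of $U$:
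\begin{enumerate}
\item[(a)] $f_n\circ\iota_n\to f,$ and the complex structures pulled back by
$\iota_n$ converge to that of $U,$ both in $\CI.$
\item[(b)] If $u_n\in\cK_n$ converge uniformly on $Y$ to $u\in\cK_0,$ then
$u_n\circ\iota_n\to u$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
By Sard's theorem there is an affine map $\lambda:\bbC^{N'}\to\bbC^2,$ with no
zero on $f(Y)\cup\{0\},$ such that $0$ is an attained, regular value of
$\lambda\circ f$ on $\Omega.$ The zeros of $\lambda\circ f$ in $V_0$ form a
finite set $\{x_1,\dots,x_k\}\subset\Omega,$ with $k\geq1.$ Choose a connected
open set $U',$ relatively compact in $\Omega,$ that contains these points and
$\overline U.$

Let $r:\cN\to U'$ be an open normal disk bundle of $f(U')$ in $\bbC^{N'}.$ We
take it so thin that its closure is a disk bundle meeting $E$ only in
$f(\overline{U'}).$ For large $n$ the set $f_n^{-1}(\cN)$ misses $Y.$ On this
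set define $R_n=r\circ f_n.$ By~\eqref{hull},
\begin{equation}\label{close}
\sup|f_n-f\circ R_n|\longrightarrow0.
\end{equation}
In particular $R_n:f_n^{-1}(\cN)\to U'$ is proper, and so has a degree $e_n.$
(All degrees may be computed on the resolution $X_n.$)

Let $x\in U',$ and let $\mu:\bbC^{N'}\to\bbC^2$ be any affine map for which
$\mu\circ f$ is a chart centered at $x.$ Suppose that this chart takes a compact
neighborhood $B\subset U'$ onto $\{|\zeta|\leq2\delta\}.$ For large $n$ the maps
$\mu\circ f_n$ and $\mu\circ f\circ R_n$ differ by less than $\delta$ on
$R_n^{-1}(B),$ and the second has modulus $2\delta$ on $R_n^{-1}(bB).$ By the
homotopy invariance of degree,
\begin{equation}\label{cover}
\mu\circ f_n:\ R_n^{-1}(B)\cap\{|\mu\circ f_n|<\delta\}
\longrightarrow\{|\zeta|<\delta\}
\end{equation}
is a proper holomorphic map of degree $e_n.$ It is finite because $V_n$ is
Stein.

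Apply this with $\mu=\lambda$ at $x_1,\dots,x_k.$ By~\eqref{hull}, for large $n$
we account in this way for all zeros of $\lambda\circ f_n,$ so there are $ke_n$
of them, with multiplicity. Their number is also the degree of
$\lambda\circ f_n/|\lambda\circ f_n|:Y\to S^3.$ By uniform convergence on $Y$
this degree is eventually the same as for $f,$ namely $k.$ Therefore $e_n=1,$
and each map~\eqref{cover} is biholomorphic.

Let $s_n$ be its inverse, and $s$ the inverse of $\mu\circ f|_B.$
From~\eqref{close} we get $R_n\circ s_n\to s,$ and then
$f_n\circ s_n\to f\circ s,$ uniformly. The latter maps are holomorphic, so they
converge in $\CI$ on smaller balls, and hence so do the maps
$R_n\circ s_n=r\circ f_n\circ s_n.$ For large $n,$ the $R_n$-preimage of
$s(\{|\zeta|<\delta/4\})$ lies in $s_n(\{|\zeta|<\delta/2\}).$ Thus $R_n$ is a
diffeomorphism over a fixed neighborhood of $x.$ We cover $\overline U$ by
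finitely many such neighborhoods and set $\iota_n=R_n^{-1}.$ The local formula
$\iota_n=s_n\circ(R_n\circ s_n)^{-1}$ proves (a).

For (b), fix $j$ and $\gamma>0.$ By (F4) there is a polynomial $P$ with
$|q_j(u-P)|<\gamma$ on $V_0.$ Write $q_jP=Q\circ F,$ with $Q$ a polynomial, and
let $q_{j,n}$ be the component of $f_n$ corresponding to $q_j.$ For large $n$ we
have $|q_{j,n}u_n-Q\circ f_n|<\gamma$ on $Y,$ and hence on $V_n.$ The $u_n$ are
uniformly bounded. Composing with $\iota_n$ and using (a), we find that
$|q_j(u_n\circ\iota_n-u)|<3\gamma$ on any given compact set, for large $n.$ As
the $q_j$ have no common zero in $\Omega,$ this proves (b).
\end{proof}

Fix $t>0$ so small that $\{-t\leq\rho\leq0\}$ misses $Z$ and is a collar with
strictly pseudoconvex level sets. For small $\eta>0,$
\begin{equation}\label{Dx}
V^t\cap\{|f|\leq\eta\}=\coprod_{x\in Z}D_x\subset\Int V^t.
\end{equation}
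Here $D_x$ is a neighborhood of $x$ homeomorphic to the cone on its boundary
$\Sigma_x,$ and $d|f|^2\neq0$ along $\Sigma_x,$ see~\cite[Chapter 2]{Lo}. The
hypersurface $\Sigma_x$ is strictly pseudoconvex, and it is connected because
$V_0$ is normal. The resolution of $D_x$ has a negative definite intersection
form, so
\begin{equation}\label{nuD}
\beta(D_x)=0,\qquad\nu(D_x)=p_g(V_0,x).
\end{equation}

For $s\in\{t,t/2\}$ let $C^s=V^s\setminus\bigcup_x\Int D_x,$ a compact connected
manifold. Apply Lemma~\ref{lem3} to a neighborhood $U$ of $C^{t/2}.$ We compose
$\iota_n$ with diffeomorphisms tending to the identity in $\CI,$ which preserves
(a) and (b), to arrange two further properties. First,
$|f_n\circ\iota_n|=\eta$ on each $\Sigma_x,$ by the implicit function theorem.
Second, by Gray's theorem, the CR-structure that $\iota_n$ induces on $\Sigma_x$
has the original plane field. These structures are then deformations of the
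structure on $\Sigma_x,$ tending to $0$ in $\CI.$

Because $b_3(X_n)=0,$ the hypersurface $\iota_n(\Sigma_x)$ bounds a compact
connected domain $D_{x,n}\subset\Int V_n.$ The maximum principle gives
$|f_n|\leq\eta$ on $D_{x,n},$ whereas $|f_n\circ\iota_n|>\eta$ just outside
$D_x.$ Hence the connected set $\iota_n(C^{t/2}\setminus\Sigma_x)$ misses
$D_{x,n}.$ It follows that the $D_{x,n}$ are pairwise disjoint, that they are
the normal Stein fillings of the deformed structures on the $\Sigma_x,$ and that
\[
V_n^s=\iota_n(C^s)\cup\bigcup_{x\in Z}D_{x,n},\qquad s\in\{t,t/2\},
\]
are strictly pseudoconvex domains in $\Int V_n,$ with boundaries
$\iota_n(bV^s).$

\begin{lemma}\label{lem4}
For large $n,$ we have
$\beta(V_n)\geq\beta(V_0)+\sum_{x\in Z}\beta(D_{x,n}).$
\end{lemma}

\begin{proof}
The space $V_n^t$ is obtained from $V^t\cong V_0$ by replacing each $D_x$ with
$D_{x,n}.$ The signature and the Euler characteristic are additive under gluing
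along closed 3-manifolds. Thus~\eqref{beta} and~\eqref{nuD} give
\[
\beta(V_n^t)=\beta(V_0)+\sum_{x\in Z}\beta(D_{x,n}).
\]
Let $X^t_n\subset X_n$ be the preimage of $V_n^t.$ The map
$H_2(X_n^t;\bbR)\to H_2(X_n;\bbR)$ preserves intersection numbers, so it
suffices to show that it is injective.

The polynomially convex set $f(V^t)\cup\{0\}$ lies in an open polynomial
polyhedron $\Pi$ whose closure misses $f(bV^{t/2}).$ For large $n$ we have
$f_n(bV_n^t)\subset\Pi,$ hence $f_n(V_n^t)\subset\Pi,$ while $f_n(bV_n^{t/2})$
misses $\Pi.$ The component $O$ of $f_n^{-1}(\Pi)\cap\Int V_n$ that contains
$V_n^t$ therefore satisfies
\[
V_n^t\subset O\subset V_n^{t/2}.
\]
The composite inclusion is a homotopy equivalence, so $H_2(V_n^t;\bbR)$ injects
into $H_2(O;\bbR).$ The set $O$ is Stein and Runge in $\Int V_n,$ so by (F3) the
latter group injects into $H_2(V_n;\bbR).$

A class in $H_2(X_n^t;\bbR)$ that vanishes in $X_n$ consequently vanishes in
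$V_n^t,$ and so is a combination of exceptional curves. Its self-intersection is
zero. The intersection matrix of the exceptional curves is negative definite, so
the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If there were no such $\epsilon,$ we could find $\Phi_n\in\cE,$ tending
uniformly to $0,$ each violating~\eqref{main}. Along a subsequence,
Lemmas~\ref{lem2} and~\ref{lem4} and equation~\eqref{nu} give
\begin{equation}\label{key}
0\leq\Rind(\cS_0,\cS_n)\leq
p_g(V_0)-p_g(V_n)-\frac12\sum_{x\in Z}\beta(D_{x,n}),
\end{equation}
which is a contradiction.

Bogomolov and de Oliveira~\cite{BdO} proved that a minimal, relatively compact,
strictly pseudoconvex surface has arbitrarily small deformations that are Stein.
Applied to a neighborhood of $X_0,$ this gives Stein structures on the manifold
$X_0$ that converge smoothly to the given complex structure. By Gray's theorem
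their boundaries define elements of $\cE$ tending to $0$ in $\CI.$ These
fillings have $p_g=0$ and $\beta=\beta(V_0),$ so by~\eqref{nu} the relative
index is $p_g(V_0).$
\end{proof}

\section{Proof of the Stability Theorem}

We keep the constructions of Section~\ref{sec2}. Let $\cK(\Sigma_x)$ be the
algebra of smooth CR-functions on $\Sigma_x.$ Let $A_x\subset\cK(\Sigma_x)$
consist of the uniform limits of smooth CR-functions of the deformed structures
on $\Sigma_x.$ This subalgebra is closed in $\cK(\Sigma_x)$ for the uniform
norm. By Lemma~\ref{lem2} we may assume that the relative index on $\Sigma_x$ is
a constant $m_x\geq0,$ and that $\codim A_x\leq m_x.$ Equations~\eqref{nu}
and~\eqref{nuD} give
\begin{equation}\label{mx}
m_x=p_g(V_0,x)-\nu(D_{x,n})\leq p_g(V_0,x).
\end{equation}
Since $p_g(V_n)\geq\sum_xp_g(D_{x,n}),$ inequality~\eqref{key} implies that
\begin{equation}\label{sum}
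m\leq\sum_{x\in Z}m_x.
\end{equation}

The inequality in Lemma~\ref{lem2} could be strict if the obstructions escaped
to high frequency. On $\Sigma_x$ we have smoothly converging embeddings, and we
exclude this with explicit approximate Szeg\H o kernels, in the manner of
Kerzman and Stein~\cite{KS}.

\begin{lemma}\label{lem5}
The codimension of $A_x$ in $\cK(\Sigma_x)$ equals $m_x.$
\end{lemma}

\begin{proof}
In this proof $\cS_0,\cS_n$ denote the Szeg\H o projectors on $\Sigma_x,$ for a
fixed density, and $d$ is a Riemannian distance. The maps
$g_n=\eta^{-1}f_n\circ\iota_n$ are CR-embeddings of the deformed structures into
the unit sphere. They converge in $\CI$ to $g_0=\eta^{-1}f.$ The real 1-forms
$\theta_n=-i\langle dg_n,g_n\rangle$ annihilate the common plane field, and
$\theta_0$ has no zeros. Thus $\theta_n=a_n\theta_0,$ with $a_n\to1$ in $\CI.$
Set
\[
\psi_n(z,w)=\frac{1-\langle g_n(z),g_n(w)\rangle}{a_n(w)}.
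\]
For $n=0$ and for large $n$ we have $\Re\psi_n\geq c\,d(z,w)^2,$ and on the
diagonal $\psi_n=0$ and $d_z\psi_n=-d_w\psi_n=-i\theta_0.$ The difference
$\psi_n-\psi_0$ vanishes to second order on the diagonal and tends to $0$ in
$\CI.$ Hence
\begin{equation}\label{phase}
|\psi_n-\psi_0|\leq\epsilon_n|\psi_0|,\qquad\epsilon_n\to0.
\end{equation}
Fix one variable, and use the imaginary part of $\psi_0$ as a coordinate in the
other. We see that $\{|\psi_0|\leq\delta\}$ has volume $O(\delta^2).$ By Schur's
test, kernels dominated by
\begin{equation}\label{schur}
4^j(1+2^j|\psi_0|)^{-3}
\end{equation}
define operators bounded on $L^2,$ uniformly in $j\geq0.$

Choose $\kappa_0\in\CI_c([0,\infty))$ equal to $1$ near $0.$ Let
$\kappa(\xi)=\kappa_0(\xi)-\kappa_0(2\xi),$ and
\[
G_0(\zeta)=\int_0^\infty\kappa_0(\xi)\,\xi e^{-\xi\zeta}d\xi,\qquad
G(\zeta)=\int_0^\infty\kappa(\xi)\,\xi e^{-\xi\zeta}d\xi.
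\]
The entire function $G,$ its derivatives, and its primitive
$G_1(\zeta)=-\int\kappa(\xi)e^{-\xi\zeta}d\xi$ decrease rapidly in
$\Re\zeta\geq0.$ Let $\cH_{n,0}$ have kernel $G_0(\psi_n),$ and for $j\geq1$ let
$\cH_{n,j}$ have kernel $4^jG(2^j\psi_n).$ These kernels are CR in $z,$ so the
operators take values in $\Im\cS_n.$ Let $T$ be a real vector field with
$\theta_0(T)=1.$ From~\eqref{phase}, \eqref{schur} and the mean value theorem,
\[
\|\cH_{n,j}\|\leq C,\qquad\|T\cH_{n,j}\|\leq C2^j,\qquad
\|\cH_{n,j}-\cH_{0,j}\|\leq C\epsilon_n.
\]

Outside a fixed neighborhood of the diagonal the kernel of $\cH_{n,j}$ is
$O(2^{-j}).$ Near the diagonal $T_z\psi_n$ is bounded away from zero, and
\[
G(2^j\psi_n)=2^{-j}(T_z\psi_n)^{-1}\,T_z\bigl[G_1(2^j\psi_n)\bigr].
\]
Therefore $\cH_{n,j}=2^{-j}(T\cH'_{n,j}+\cH''_{n,j}),$ with $\cH'_{n,j}$ and
$\cH''_{n,j}$ uniformly bounded. The same arguments apply in the variable $w.$
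An integration by parts now gives
\[
\|\cH_{n,i}^*\cH_{n',j}\|+\|\cH_{n,i}\cH_{n',j}^*\|\leq C2^{-|i-j|},
\]
uniformly in $n$ and $n'.$ By the Cotlar--Stein lemma $\cH_n=\sum_j\cH_{n,j}$
converges strongly. The same lemma, applied to the differences, gives
\begin{equation}
\|\cH_n-\cH_0\|\leq C\sum_{k\in\bbZ}\min\{\epsilon_n,2^{-|k|/2}\}
\longrightarrow0.
\end{equation}

The kernel of $\cH_0$ is $(\psi_0+0)^{-2},$ and $\psi_0$ is the polarization of
the defining function $1-|g_0|^2$ of $D_x.$ By the theorem of Boutet de Monvel
and Sj\"ostrand~\cite{BS}, which applies because $\dbarb$ has closed range, the
kernel of $\cS_0$ is
\[
b(z,w)(\psi_0+0)^{-2}+b'(z,w)\log\psi_0,
\]
with $b,b'$ smooth. Let $b_0$ denote multiplication by $b(w,w).$ The kernel of
$\cR=\cH_0b_0-\cS_0$ is $O(|\psi_0|^{-3/2}).$ Its part in $\{|\psi_0|<\delta\}$
has operator norm $O(\delta^{1/2})$ and the rest is a bounded kernel, so $\cR$
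is compact.

If $v_n\in\Im\cS_0$ are unit vectors orthogonal to $\Im\cS_n,$ then
\[
0=\langle\cH_nb_0v_n,v_n\rangle=1+\langle\cR v_n,v_n\rangle+o(1).
\]
Hence no subsequence of the $v_n$ tends weakly to zero. The space
$\Im\cS_0\cap\ker\cS_n$ contains $m_x$ orthonormal vectors $v_n^j.$ Along a
subsequence they converge weakly to vectors $v^j\in\Im\cS_0.$ The limits are
linearly independent, by the preceding observation applied to linear
combinations. Every element of $A_x$ is orthogonal to the $v^j,$ and
$\cK(\Sigma_x)$ is dense in $\Im\cS_0.$ Thus $\codim A_x\geq m_x.$
\end{proof}

\begin{lemma}\label{lem6}
The algebra $A_x$ contains each $u\in\cK(\Sigma_x)$ whose germ at $x$ lies in
$\fm_x^{2m_x}.$
\end{lemma}

\begin{proof}
For every polynomial $P,$ the product $q_jP$ is a polynomial in $f,$ and so lies
in $A_x.$ By~\eqref{Dx} the union of the $D_x$ is polynomially convex, so (F4)
gives $q_j\cK(\Sigma_x)\subset A_x.$ As $\eta$ is small, $q_j$ is a power of
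$z_j-x_j$ times a function with no zero on $D_x.$ Hence there is a $k$ such that
$(z-x)^\alpha\cK(\Sigma_x)\subset A_x$ whenever $|\alpha|=k.$

Let $\pi:\cK(\Sigma_x)\to R=\cO_{V_0,x}/\fm_x^k$ be the natural map. By Cartan's
Theorem B, $A_x$ contains $\cO(V')\cap\ker\pi.$ The map $\pi$ is continuous in
the uniform norm and has finite rank, and $\cO(V')$ is dense. It follows that
$\cO(V')\cap\ker\pi$ is dense in $\ker\pi.$ Therefore $A_x=\pi^{-1}(R')$ for a
unital subalgebra $R'\subset R$ of codimension $m_x.$

For the filtration by powers of $\fm_x,$ the graded subalgebra
$\gr R'\subset\gr R$ also has codimension $m_x.$ So the set
$\Gamma=\{i\geq0:\gr_iR'=\gr_iR\}$ omits at most $m_x$ non-negative integers. It
is closed under addition, because $\gr R$ is generated in degree one. If
$i\notin\Gamma,$ then for each $0\leq l\leq i$ one of $l$ and $i-l$ is omitted,
and hence $i+1\leq2m_x.$ Thus $\Gamma$ contains every $i\geq2m_x.$ Descending
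induction on $i$ gives $\fm_x^{2m_x}R\subset R'.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The topology $\tau$ is metrizable. For the first two assertions it therefore
suffices to show that every subsequence has a further subsequence for which
$u\in A.$ So we may make all of the selections above. Consider the restriction
map
\begin{equation}\label{res}
\cK_0\longrightarrow\bigoplus_{x\in Z}\cK(\Sigma_x)/A_x.
\end{equation}
It is onto, by (F4) applied to the set~\eqref{Dx}. By Lemma~\ref{lem5} its
kernel has codimension $\sum m_x,$ and by Lemma~\ref{lem3}(b) the kernel
contains $A.$ Combining this with Lemma~\ref{lem2} and~\eqref{sum}, we obtain
\[
\sum_{x\in Z}m_x\leq\codim A\leq m\leq\sum_{x\in Z}m_x.
\]
Hence $A$ is exactly the kernel of~\eqref{res}, and its codimension is $m.$
By~\eqref{mx} and Lemma~\ref{lem6} this kernel contains every function
satisfying~\eqref{jet}; at smooth points of $Z$ we have $m_x=0,$ and there is no
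condition.

For the last assertion take $\tau=\cC^0,$ and start from a subsequence on which
the index is positive. Then $\codim A=m>0.$
\end{proof}

\section{Proof of Closedness in the Uniform Topology}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let a sequence in $\cE$ converge uniformly to an element of $\Def(Y,H,\cS_0).$
We take the limit as the reference structure, and denote its operator by
$\dbarb.$ The sequence is then represented by deformations $\Phi_n$ tending
uniformly to $0.$ Without assuming embeddability, there are a generalized
Szeg\H o projector $\cS$ and an operator $\cP\in\Psi_H^{-1}$ such that
$\cP\dbarb-(I-\cS)$ is smoothing. This follows from
\cite[Proposition 25.4, Corollaries 25.64 and 25.67]{BG}, on correcting the
approximate projector found there by a smoothing operator.

Let $W=W^{1,2}.$ The restriction of $\dbarb:W\to L^2$ to $W\cap\ker\cS$ has
closed range and a kernel of finite dimension $e.$ Let $W'$ be a closed
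complement to this kernel in $W\cap\ker\cS,$ and let $\pi:W\to W/W'$ be the
quotient map. Since $\dbarb$ is bounded below on $W',$
\[
\|u\|_W\leq C\bigl(\|\pi u\|+\|\dbarb u\|_{L^2}\bigr)\quad\text{for }u\in W.
\]
On $W_n=W\cap\Im\cS_n$ we have
$\|\dbarb u\|_{L^2}\leq C\|\Phi_n\|_{L^\infty}\|u\|_W.$ For large $n$ it follows
that
\begin{equation}\label{below}
\|u\|_W\leq 2C\|\pi u\|\quad\text{for }u\in W_n.
\end{equation}
In particular $\pi$ is injective on $W_n.$ By (F2) and~\eqref{nu}, its image
$\pi W_n$ is closed, of codimension
\[
e+\Rind(\cS,\cS_n)\leq e+\Rind(\cS,\cS_1)+\nu(V_1).
\]

By Lemma~\ref{lem1}, after passing to a subsequence, there is a subspace of
finite codimension in $W/W'$ each element $v$ of which is a limit of vectors
$\pi u_n,$ with $u_n\in W_n.$ By~\eqref{below} the $u_n$ are bounded in $W.$ A
weak limit point $u$ satisfies $\dbarb u=0$ and $\pi u=v.$ Thus $\ker\dbarb+W'$
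has finite codimension in $W,$ and so $\dbarb W$ is closed in $L^2.$ This gives
the estimate
\[
\dist_{L^2}(u,\ker\dbarb)\leq C\|\dbarb u\|_{L^2}
\]
for smooth $u.$ By Friedrichs' lemma it holds on the maximal domain of $\dbarb.$
Hence $\dbarb$ has closed range in $L^2,$ which implies that the limiting
structure is embeddable, see~\cite{Bu,Ko}.
\end{proof}

\noindent
{\bf Remarks on Large Deformations:}\,
In view of~\eqref{nu}, the inequalities~\eqref{main} are equivalent to
\[
\beta(V_0)\leq\beta(V_1)\leq\beta(V_0)+2\bigl(p_g(V_0)-p_g(V_1)\bigr).
\]
In particular, $b_2^++b_2^0$ is constant among the fillings of structures
uniformly close to the boundary of a Stein manifold.

Neither inequality in~\eqref{main} survives if the smallness hypothesis is
dropped. Baykur and Van Horn-Morris~\cite{BV} constructed contact 3-manifolds
having Stein fillings of arbitrarily large Euler characteristic. By the
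estimates of Stipsicz quoted in~\cite{Ep4}, $b_2^+$ is unbounded among these
fillings. The relative index between two of them therefore takes arbitrarily
large values of both signs, although $p_g=0$ throughout.

The $\epsilon$ in Theorem~\ref{thm1} comes from a compactness argument, and we
have no estimate for it. We also leave open the question, raised at the end
of~\cite{Ep4}, of a lower bound for the relative index on all of
$\cE\cap\{\|\Phi\|_{L^\infty}<1-\delta\},$ for every $\delta>0.$

{\small
\begin{thebibliography}{99}

\bibitem{AN} A.~Andreotti and R.~Narasimhan, \emph{A topological property of
Runge pairs}, Ann. of Math. 76 (1962), 499--509.

\bibitem{BV} R.~\.I.~Baykur and J.~Van Horn-Morris, \emph{Families of contact
3-manifolds with arbitrarily large Stein fillings}, J. Differential Geom. 101
(2015), 423--465.

\bibitem{BG} R.~Beals and P.~Greiner, \emph{Calculus on Heisenberg Manifolds},
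Ann. of Math. Studies 119, Princeton Univ. Press, 1988.

\bibitem{BdO} F.~Bogomolov and B.~de Oliveira, \emph{Stein small deformations of
strictly pseudoconvex surfaces}, Contemp. Math. 207 (1997), 25--41.

\bibitem{BS} L.~Boutet de Monvel and J.~Sj\"ostrand, \emph{Sur la singularit\'e
des noyaux de Bergman et de Szeg\H o}, Ast\'erisque 34--35 (1976), 123--164.

\bibitem{Bu} D.~Burns, \emph{Global behavior of some tangential Cauchy--Riemann
equations}, in Partial Differential Equations and Geometry, Dekker, 1979,
51--56.

\bibitem{CL} D.~Catlin and L.~Lempert, \emph{A note on the instability of
embeddings of Cauchy--Riemann manifolds}, J. Geom. Anal. 2 (1992), 99--104.

\bibitem{CCY} S.~Chanillo, H.-L.~Chiu and P.~Yang, \emph{Embeddability for
3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J.
161 (2012), 2909--2921.

\bibitem{El} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations},
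Invent. Math. 47 (1978), 139--147.

\bibitem{Ep1} C.~L.~Epstein, \emph{A relative index on the space of embeddable
CR-structures, I, II}, Ann. of Math. 147 (1998), 1--59, 61--91.

\bibitem{Ep3} C.~L.~Epstein, \emph{Subelliptic $\mathrm{Spin}_{\bbC}$ Dirac
operators, III. The Atiyah--Weinstein conjecture}, Ann. of Math. 168 (2008),
299--365.

\bibitem{Ep4} C.~L.~Epstein, \emph{Subelliptic $\mathrm{Spin}_{\bbC}$ Dirac
operators, IV. Proof of the relative index conjecture}, arXiv:1203.5456;
published as an addendum to~\cite{Ep3}, Ann. of Math. 176 (2012), 1373--1380.

\bibitem{EH} C.~L.~Epstein and G.~M.~Henkin, \emph{Stability of embeddings for
pseudoconcave surfaces and their boundaries}, Acta Math. 185 (2000), 161--237.

\bibitem{EM} C.~L.~Epstein and R.~Melrose, \emph{Contact degree and the index of
Fourier integral operators}, Math. Res. Lett. 5 (1998), 363--381.

\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Estimates for the $\dbarb$
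complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974),
429--522.

\bibitem{Ga} T.~W.~Gamelin, \emph{Embedding Riemann surfaces in maximal ideal
spaces}, J. Funct. Anal. 2 (1968), 123--146.

\bibitem{HL} G.~M.~Henkin and J.~Leiterer, \emph{Andreotti--Grauert Theory by
Integral Formulas}, Progr. Math. 74, Birkh\"auser, 1988.

\bibitem{HY} C.-Y.~Hsiao and P.-L.~Yung, \emph{Solving the Kohn Laplacian on
asymptotically flat CR manifolds of dimension 3}, Adv. Math. 281 (2015),
734--822.

\bibitem{KS} N.~Kerzman and E.~M.~Stein, \emph{The Szeg\H o kernel in terms of
Cauchy--Fantappi\`e kernels}, Duke Math. J. 45 (1978), 197--224.

\bibitem{Ko} J.~J.~Kohn, \emph{The range of the tangential Cauchy--Riemann
operator}, Duke Math. J. 53 (1986), 525--545.

\bibitem{Le1} L.~Lempert, \emph{Embeddings of three dimensional Cauchy--Riemann
manifolds}, Math. Ann. 300 (1994), 1--15.

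\bibitem{Le2} L.~Lempert, \emph{Algebraic approximations in analytic geometry},
Invent. Math. 121 (1995), 335--353.

\bibitem{LS} X.~Li and G.~Su, \emph{On a holomorphic family of Stein manifolds
with strongly pseudoconvex boundaries}, J. Geom. Anal. 30 (2020);
arXiv:1902.07365.

\bibitem{Lo} E.~Looijenga, \emph{Isolated Singular Points on Complete
Intersections}, London Math. Soc. Lecture Notes 77, Cambridge Univ. Press, 1984.

\bibitem{Ta} Y.~Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for
embeddable CR manifolds}, Duke Math. J. 169 (2020), 3417--3438.

\end{thebibliography}}

\end{document}
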